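\documentclass[british,a4paper]{amsart}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\p}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gr}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Tt}{\mathcal{T}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dg}[1]{\langle#1\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\coker}{coker}

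\begin{document}

\title{Varieties with an odd number of apparent triple points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth variety of dimension $2m$ in $\p^{3m+1}$ has a finite number $t$ of
trisecant lines through a general point. We prove that $t$ can be odd only in
dimensions $2$, $4$, $8$ and $16$, and that $t$ is divisible by a power of two
which grows exponentially with $m$. We then show that the only smooth variety
of dimension greater than eight with one apparent triple point is the projected
Severi variety of type $E_6$. In dimension eight such a variety is either the
projected Grassmannian $\Gr(1,5)$ or a prime Fano variety of index three.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex variety of dimension $2m$ in $\p^{3m+1}$. Its
projection from a general point has a double locus of dimension $m$, whose
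degree we denote by $b(X)$, and a finite number $t(X)$ of triple points, called
the \emph{apparent triple points} of $X$. Thus $t(X)$ is the number of
trisecant lines through a general point, and when $t(X)=1$ these lines generate
a congruence of order one.

Varieties with one apparent multiple point have mostly been studied in low
dimension or in codimension two. For one apparent double point, see
\cite{CMR}. The surfaces of $\p^4$ with one apparent triple point go back to
Ascione, Severi and Marletta (see \cite{DP4}); the smooth ones are the projected
Veronese surface and the Bordiga surface. In \cite{DP5} De Poi classifies the
smooth codimension two subvarieties of $\p^n$ whose $(n-1)$-secant lines form
an irreducible first order congruence. He bounds their dimension by means of a
known case of Hartshorne's conjecture. For trisecant lines in higher
codimension this way is closed, because $2m<\frac23(3m+1)$ and Hartshorne's
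conjecture says nothing.

The main examples in higher codimension are the projections of the four Severi
varieties, of dimensions $2$, $4$, $8$ and $16$; see Iliev and Manivel
\cite{IM}. Peskine \cite{Pe} proves that their trisecants give the only
Cohen--Macaulay first order congruences of secant index three with smooth
fundamental scheme. His hypothesis forces $X$ to be non linearly normal, so
that Zak's classification \cite{Z} applies; it fails already for the Bordiga
surface. We show here that the four Severi dimensions are imposed by the parity
of $t(X)$ alone, with no hypothesis on the congruence or on linear normality.

The proof is topological. By the Barth--Larsen theorem, the normal bundle of
$X$ agrees in $K$-theory with a class of the projective space, up to a class of
high filtration. We carry this decomposition to the double locus, and apply
there the Wu and Riemann--Roch formulae. Characteristic classes were used to
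restrict the dimension of secant defective varieties by Fujita and Roberts
\cite{FR}. Atiyah and Berndt \cite{AB} suggested that Zak's theorem should have
an explanation in $K$-theory, as the Hopf invariant one theorem has. Nash
\cite{N} found one, by using the Barth--Larsen theorem in $K$-theory to reprove
Russo's divisibility property \cite{R}. These works concern secant defective
varieties, while ours need not be defective. Parity theorems for multiple
points are also known for real immersions, see Eccles \cite{E}.

The plan is the following. In Section~\ref{sec:1} we fix the notation and
collect the topological results. Section~\ref{sec:2} contains the examples. In
Section~\ref{sec:3} we obtain the multiple point formulae that we need, and in
Section~\ref{sec:4} we deduce our main result, where $v$ denotes the $2$-adic
valuation:

\begin{thm}\label{thm:A}
Let $X\subset\p^{3m+1}$ be a smooth irreducible variety of dimension $2m\ge2$.
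\begin{enumerate}
\item\label{A1} If $t(X)$ or $b(X)$ is odd, then $\dim X\in\{2,4,8,16\}$.
In each of these dimensions there is a variety for which both are odd.
\item\label{A2} Both $v(t(X))$ and $v(b(X))$ are at least
$\frac{m-2}{4}-\log_2m$. In particular, if the trisecant lines of $X$ fill up
the space, then $t(X)\ge 2^{(m-2)/4}/m$.
\end{enumerate}
\end{thm}

In Section~\ref{sec:5} we combine these methods with a study of the fundamental
locus of the congruence, and obtain the following list:

\begin{thm}\label{thm:B}
Let $X\subset\p^{3m+1}$ be a smooth irreducible variety of dimension $2m>4$
with one apparent triple point. Then $m=4$ or $m=8$, and
\begin{enumerate}
\item for $m=8$, $X\subset\p^{25}$ is an isomorphic projection of the Severi
variety of type $E_6$;
\item for $m=4$, $X\subset\p^{13}$ is one of the following:
\begin{enumerate}
\item an isomorphic projection of $\Gr(1,5)\subset\p^{14}$;
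\item\label{open} a linearly normal Fano variety with $\Pic X=\Z H$ and
$K_X=-3H$, where $H$ is the hyperplane class.
\end{enumerate}
\end{enumerate}
\end{thm}

Two questions are left open. We know no variety as in case \eqref{open}, and we
conjecture that there is none, but we have not excluded it. We also do not
classify the fourfolds of $\p^7$ with one apparent triple point; three families
of them appear in Section~\ref{sec:2}.

\section{Notation, definitions and topological results}\label{sec:1}

We work over $\mathbb C$ and refer to \cite{Fu} for intersection theory.
Throughout, $N=3m+1$, and $X\subset\p^N$ is a smooth irreducible projective
variety of dimension $2m$ and degree $d$, with hyperplane class $H$ and normal
bundle $\N$. The self-intersection formula reads $c_{m+1}(\N)=dH^{m+1}$. Obvious
pull-backs are omitted from the notation.

Let $\I$ be the scheme of triples $(L,\xi,p)$, where $L$ is a line,
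$\xi\subset L\cap X$ is a subscheme of length three, and $p\in L$. By the
Aligned Hilbert Scheme Theorem of Gruson and Peskine \cite{GP}, the general
fibre of $\I\to\p^N$ is finite and reduced (possibly empty), and each of its
lines meets $X$ in exactly three reduced points.

\begin{df}
Let $p\in\p^N$ be general. We denote by $t=t(X)$ the number of points of $\I$
over $p$. The \emph{double locus} $D$ is the scheme of the length two
subschemes of $X$ whose span contains $p$. It is empty or smooth of pure
dimension $m$, and it maps to the space $\p^{3m}$ of the lines through $p$. We
denote by $b=b(X)$ the degree of $D$ with respect to this map.
\end{df}

In the rest of this section $m\ge3$, and we put
\[
r:=\lceil m/2\rceil .
\]
Larsen's theorem \cite{L} says that $\pi_i(\p^N,X)=0$ for
$i\le 2\dim X-N+1=m$. In particular $\Pic X=H^2(X,\Z)=\Z H$, and we write
$c_1(\N)=\gamma H$. For a compact manifold $Y$, let $K(Y)$ be its complex
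topological $K$-group, and let $F^rK(Y)$ be the subgroup of the classes that
vanish on the $(2r-2)$-skeleton, or equivalently on the $(2r-1)$-skeleton.

\begin{lem}\label{lem:split}
In $K(X)$ we can write $\N=\nu+\rho$, where $\rho\in F^rK(X)$ and
$\nu=\sum_{a\ge2}n_a\OO(a)$ is a finite sum with $n_a\in\Z$ and
$\sum n_a=m+1$.
\end{lem}

\begin{proof}
Since $2r-2\le m-1$, a linear inclusion $\p^{r-1}\subset\p^N$ is homotopic to a
continuous map $\iota:\p^{r-1}\to X$, and $\iota$ is bijective on $\pi_i$ for
$i\le2r-2$. Hence the inclusion of the $(2r-2)$-skeleton of $X$ factors through
$\iota$ up to homotopy. The classes $\OO(a)$ with $a\ge2$ generate the group
$K(\p^{r-1})$, so we can choose $\nu$ with $\iota^*\nu=\iota^*\N$.
\end{proof}

We fix such a decomposition. We say that a rational cohomology class is
\emph{divisible by $2^k$} if it is $2^k$ times the image of a class with
coefficients in $\Z_{(2)}$. Let $\alpha(i)$ be the sum of the binary digits of
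$i$, so that $v(i!)=i-\alpha(i)$.

\begin{lem}\label{lem:adams}
Let $Y$ be a smooth projective scheme of pure dimension, and let
$\sigma\in F^rK(Y)$.
\begin{enumerate}
\item Rationally, $\ch_i(\sigma)=0$ for $i<r$ and $c_i(\sigma)=0$ for $0<i<r$.
For $i\ge r$, $\ch_i(\sigma)$ is divisible by $2^{r-i}$.
\item For $1\le i\le 2r$, $c_i(\sigma)$ is divisible by $2^{r-1-\alpha(i-1)}$.
\item If $q:Y\to Y'$ is a morphism to a smooth projective scheme of the same
pure dimension, then $q_!\sigma\in F^rK(Y')$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $\sigma$ comes from the $(2r-1)$-connected complex obtained by
collapsing the $(2r-1)$-skeleton. For such a complex, (1) is the $2$-primary
part of Adams' integrality theorem \cite[Theorem~1]{Ad}.

For (2) we use the identity
\begin{equation}\label{eq:newton}
c(\sigma)=\exp\Bigl(\sum_{i\ge r}(-1)^{i-1}(i-1)!\,\ch_i(\sigma)\Bigr).
\end{equation}
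By (1), the $i$-th term of the sum is divisible by $2^{r-1-\alpha(i-1)}$. The
only other contribution in degree at most $2r$ is
$\frac12((r-1)!)^2\ch_r(\sigma)^2$. If $k=v((r-1)!)$, it is divisible by
$2^{2k-1}$, and $2k-1\ge k-1=r-1-\alpha(2r-1)$.

For (3), lift $q$ to a differentiable embedding $Y\subset Y'\times\mathbb C^k$
with complex normal bundle of rank $k$. Then $q_!$ is the composition of the
Thom isomorphism, the pull-back by the collapsing map, and the inverse of the
Bott isomorphism. The first sends $F^r$ to $F^{r+k}$, the second preserves the
filtration, and the third sends $F^{r+k}$ to $F^r$.
\end{proof}

We recall that on algebraic classes $q_!$ agrees with the direct image of
coherent sheaves \cite{BFM}.

Now let $g:Y\to\p^M$ be a morphism, with $Y$ smooth and projective of pure
dimension $n$. Let $\eta$ be the hyperplane class and
$\N_g:=g^*\Tt_{\p^M}-\Tt_Y$. For $z\in H^{2a}(Y)$ we put
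$\dg z:=\int_Yz\,\eta^{n-a}$, so that $g_*z=\dg z\eta^{M-n+a}$. The Wu formula
$\Sq(g_*z)=g_*(c(\N_g)\Sq z)$ for classes modulo two \cite{AH2} becomes
\begin{equation}\label{eq:wu}
\bigl\langle[c(\N_g)\Sq z]_{a+i}\bigr\rangle\equiv\binom{M-n+a}{i}\dg z\pmod 2,
\end{equation}
where $[\ \cdot\ ]_k$ is the component in $H^{2k}$. For the embedding of $X$,
with $z=1$ and $i=1$, it gives
\begin{equation}\label{eq:wu1}
\gamma d\equiv(m+1)d\pmod2 .
\end{equation}
The next lemma is the corresponding consequence of Riemann--Roch.

\begin{lem}\label{lem:rr}
Let $g:Y\to\p^{3m}$ be as above, with $\dim Y=m$. Suppose that
$\N_g=\sum_{a\ge1}e_a\OO(a)+\rho'$ with $\rho'\in F^rK(Y)$, and put
$e:=\sum_{a\ \mathrm{even}}e_a$.
\begin{enumerate}
\item\label{rr1} For $0\le i<r$ we have
$v\bigl(\dg1\binom ei\bigr)\ge i/2$.
\item\label{rr2} Let $m\in\{3,6,8\}$ and $\sigma\in F^rK(Y)$. Then
\[
2\dg{\ch_{r+1}(\sigma)}\equiv(e+r)\dg{\ch_r(\sigma)}\pmod 2 .
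\]
If $\dg{\ch_r(\sigma)}$ is even, then $\dg{c_i(\sigma)}$ is even for
$1\le i\le m$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $y=\exp(-\eta)=1+2\zeta$. Then
$\td(\OO(a))^{-1}=\varphi_a\cdot(1-y)/\eta$, where
\[
\varphi_a=\frac{1+y+\dots+y^{a-1}}a
=\prod_{\omega^a=1,\ \omega\ne1}\Bigl(1+\frac{2\zeta}{1-\omega}\Bigr).
\]
The root $\omega=-1$ gives the factor $1+\zeta$. For all the other roots
$v(1-\omega)\le\frac12$, where $v$ is extended to $\overline{\mathbb Q}_2$.
Therefore
\[
\Phi:=\prod_a\varphi_a^{e_a}=(1+\zeta)^e\,\Psi,
\]
where $\Psi(0)=1$ and the coefficients of $\zeta^i$ in $\Psi$ and $\Psi^{-1}$
have valuation at least $i/2$. In particular $\Phi\equiv(1+\zeta)^e\pmod2$.

For $\sigma\in K(Y)$ put $w_i=\dg{[\ch(\sigma)\td(\rho')^{-1}]_i}$. Since
$\sum e_a=2m$, the Riemann--Roch theorem \cite{AH1} gives
\[
\ch(g_!\sigma)=g_*\bigl(\ch(\sigma)\td(\N_g)^{-1}\bigr)
=(1-y)^{2m}\,\Phi\sum_iw_i\eta^i .
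\]
The left hand side is a polynomial in $y-1=2\zeta$ with integer coefficients,
so
\begin{equation}\label{eq:int}
\Phi\sum_iw_i\eta^i\equiv\sum_ik_i(2\zeta)^i\pmod{\zeta^{m+1}},\qquad k_i\in\Z .
\end{equation}
For $\sigma=1$ we have $w_0=\dg1$ and $w_i=0$ for $0<i<r$. Multiplying
\eqref{eq:int} by $\Psi^{-1}$ we obtain the first assertion.

For the second one, put $x_i=2^{i-r}\dg{\ch_i(\sigma)}$, which lies in
$\Z_{(2)}$ by Lemma~\ref{lem:adams}. We have $2^{i-r}w_i=x_i$ for $i<2r$. For
$i=2r=m$ the two numbers differ by $2^r\dg{\ch_r(\sigma)\td_r(\rho')}$. This
is even, because $\td_r(\rho')=0$ if $r=3$ and $\td_r(\rho')=\ch_4(\rho')/120$
if $r=4$. Moreover $-\eta/2=\frac12\log(1+2\zeta)$ has coefficients in
$\Z_{(2)}$ and is congruent to $\zeta+\zeta^2$ modulo two. Dividing
\eqref{eq:int} by $(2\zeta)^r$ we get
\[
\sum_{i=r}^mx_i(\zeta+\zeta^2)^{i-r}\equiv x_r(1+\zeta)^{-e-r}
\pmod{2,\ \zeta^{m-r+1}}.
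\]
Hence $x_{r+1}\equiv(e+r)x_r$, and if $x_r$ is even then all the $x_i$ are
even. For our three values of $m$ we have $\alpha(i-1)\le r-1$ whenever
$i\le m$. So by \eqref{eq:newton}, $\dg{c_i(\sigma)}$ is a multiple of $x_i$ in
$\Z_{(2)}$, up to the even term $2\dg{\ch_3(\sigma)^2}$ when $i=m=6$, or
$18\dg{\ch_4(\sigma)^2}$ when $i=m=8$.
\end{proof}

\section{Examples of first order congruences of trisecant lines}\label{sec:2}

The following constructions are known. The first one shows that the list of
dimensions in Theorem~\ref{thm:A} cannot be shortened.

\subsection{Projections of the Severi varieties}\label{ssec:sev}
A \emph{Severi variety} is a smooth nondegenerate variety of dimension $2m$ in
$\p^{3m+2}$ which can be projected isomorphically to $\p^{3m+1}$. By Zak's
theorem \cite[Chapter~IV]{Z} there are four of them: the Veronese surface,
$\p^2\times\p^2$, $\Gr(1,5)$ and the variety of type $E_6$, with $m=1,2,4,8$.

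Let $X$ be the projection of one of them. The universal line over the
congruence of its trisecants is the blow-up of $\p^{3m+1}$ along $X$ \cite{IM},
so $t(X)=1$. A general line through the centre of projection meets the secant
variety, which is a cubic, in three points. The secant lines through each of
these points fill up a $\p^{m+1}$. Hence the double locus consists of three
linear spaces, and $b(X)=3$.

\subsection{Matrices with linear entries}
Let $A$ be a general $3\times(m+3)$ matrix of linear forms on $\p^{3m+1}$, with
$m=1$ or $2$. Its maximal minors define a smooth variety $X$ of dimension $2m$,
namely the Bordiga surface or a fourfold of degree $10$. On a trisecant line
through a point $p\notin X$ these cubics are proportional, so the kernel of $A$
is constant off $X$. The line therefore lies in the linear space
$\{x\mid A(x)\ker A(p)=0\}$, which is given by $3m$ equations and is a line for
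general $p$. On this line $A$ reduces to a $3\times3$ matrix, whose determinant
cuts out $X$. Thus $t(X)=1$.

The same argument applies to the fourfold of degree $14$ defined by the
$6\times 6$ Pfaffians of a general skew-symmetric $7\times7$ matrix of linear
forms on $\p^7$. Here the kernel of $A(p)$ imposes six linear conditions, and
on the resulting line $A$ reduces to a skew-symmetric $6\times6$ matrix.

\begin{rmk}
For a complete intersection of type $(d_0,\dots,d_m)$ the formulae of the next
section give $t=\frac16\prod d_i(d_i-1)(d_i-2)$, which is $6^m$ for cubics.
Together with Theorem~\ref{thm:A}, this shows that the least nonzero value of
$t$ grows exponentially with $m$.
\end{rmk}

\section{Multiple point formulae}\label{sec:3}

The formulae of this section are instances of Kleiman's method of iteration
\cite{K}. We derive them because we need the centre of projection to move.

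Write $\p^N$ as the space of lines in a vector space $V$. On the variety of
pairs $(p,L)$ with $p\in L$ there are tautological subbundles
$\OO(-h)\subset S\subset V\otimes\OO$ of ranks one and two, and we define
$\lambda$ by $S/\OO(-h)=\OO(-\lambda)$. On the universal line, $\OO(H)$ is
isomorphic to $\OO(\lambda)$ away from the section $p$. A relative divisor of
degree $k$ which is disjoint from this section has class $k(H-h)$.

Let $T\subset\p^N\setminus X$ be a general point or a general line, and let
$\I_T$ be its inverse image in $\I$. Let $D_T$ be the scheme of the pairs
$(p,\xi)$, where $\xi\subset X$ has length two and $p\in T$ lies in the span of
$\xi$. Let $q:Z_T\to D_T$ be the universal subscheme, and let
$j:Z_T\to X\times T$ be the natural map. The schemes $D_T$ and $Z_T$ are the
inverse images of $T$ in $\p^1$-bundles over the Hilbert square of $X$ and over
the blow-up of the diagonal of $X\times X$. By Kleiman's transversality theorem
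they are smooth of pure dimension $m+\dim T$, or empty. When $T$ is a point we
have $h=0$ and $D_T=D$, and we write $Z$ for $Z_T$. On $Z$ we have
$H=q^*\eta$, so $\int_ZH^m=2b$.

\begin{prop}\label{prop:mpf}
We have
\begin{align}
j_*[Z_T]&=d(H^m+H^{m-1}h)-c_m(\N-\OO(H-h)),\label{eq:double}\\
3t&=db-\int_Zc_m(\N-\OO(2H)).\label{eq:triple}
\end{align}
If $T$ is a line and $\I_T$ has pure dimension one, then
\begin{equation}\label{eq:line}
3\int_{\I_T}\lambda\equiv-\int_{Z_T}H\,c_m(\N-\OO(2H-2h))\pmod d .
\end{equation}
\end{prop}

\begin{proof}
Let $f:P\to\p^N$ be a morphism with $P$ smooth and projective. Suppose that
$f^{-1}(X)$ contains a Cartier divisor $E$, and that the residual scheme $R$
has pure codimension $m+1$. The residual intersection formula
\cite[\S9.2]{Fu} gives, on $P$,
\begin{equation}\label{eq:res}
[R]=dH^{m+1}\cap[P]-c_m(\N-\OO(E))\cap[E].
\end{equation}

First let $P\to X\times T$ be the family of the lines joining $x\in X$ to
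$p\in T$, and let $E$ be the section $x$. Then $R=Z_T$. Here
$S=\OO(-H)\oplus\OO(-h)$, so pushing \eqref{eq:res} forward to $X\times T$ we
obtain \eqref{eq:double}.

Next let $P$ be the universal line over $D_T$, and let $E=Z_T$. Then $R$
parametrizes the triples $(p,\xi,x)$ such that the divisor $\xi+x$ of the line
is contained in $X$. So $R$ is the universal subscheme over $\I_T$, which is
finite and flat of degree three. If $T$ is a point, then $\int_PH^{m+1}=b$ and
we get \eqref{eq:triple}. If $T$ is a line, we intersect \eqref{eq:res} with
$H$, which equals $\lambda$ on $R$, and we get \eqref{eq:line}.
\end{proof}

\begin{prop}\label{prop:normal}
Let $g:D\to\p^{3m}$ be the natural map. Then
\[
\N_g=q_!(\N-\OO(2)),\qquad \N_{gq}=q^*\N_g+\OO(2)-\OO(1),\qquad
q_!\OO=\OO+\OO(-1).
\]
\end{prop}

\begin{proof}
The space $\p^N\setminus\{p\}$ is the total space of $\OO(1)$ over $\p^{3m}$.
So $Z$ is a divisor in the total space of $\OO_D(1)$, given by a monic
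quadratic equation, with normal bundle $\OO(2)$. This proves the last two
equalities.

The monic quadratic equations form the total space $U$ of $\OO(1)\oplus\OO(2)$
over $\p^{3m}$. Locally, $D\subset U$ is defined by the $2(m+1)$ coefficients
of the remainders of $m+1$ local equations of $X$ modulo the quadratic
equation. Since $D$ is smooth of codimension $2(m+1)$, its normal bundle in $U$
is $q_*\N$. Hence $\N_g=q_!\N-\OO(1)-\OO(2)=q_!(\N-\OO(2))$.
\end{proof}

\section{Divisibility of the number of apparent triple points}\label{sec:4}

In this section $m\ge3$, and we may suppose that $D$ is not empty, since
otherwise $b=t=0$. By Lemmas~\ref{lem:split} and \ref{lem:adams} and
Proposition~\ref{prop:normal},
\[
\N_g=\sum_an_a\bigl(\OO(a)+\OO(a-1)\bigr)-\bigl(\OO(2)+\OO(1)\bigr)+\rho',
\qquad\rho':=q_!\rho\in F^rK(D).
\]
The essential point is that exactly one of $a$ and $a-1$ is even. Counted with
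their multiplicities, there are therefore $m$ even and $m$ odd twists in
$\N_g$, whatever $\nu$ may be. So Lemma~\ref{lem:rr} applies to $D$ with $e=m$,
and to $Z$ with $e=m+1$. Moreover $c(\N_g)\equiv(1+\eta)^mc(\rho')\pmod 2$.
Formula \eqref{eq:wu} with $z=1$ says that
$\sum_i\dg{c_i(\N_g)}_D\,x^i\equiv b(1+x)^{2m}$ modulo $(2,x^{m+1})$. Dividing
by $(1+x)^m$ we obtain
\begin{equation}\label{eq:star}
\dg{c_i(\rho')}_D\equiv b\binom mi\pmod2,\qquad 0\le i\le m .
\end{equation}

Write $c(\nu)=\sum\kappa_iH^i$, with $\kappa_i\in\Z$ and $\kappa_1=\gamma$.
Since $\int_ZH^m$ is even, \eqref{eq:triple} gives
\begin{equation}\label{eq:par}
t\equiv db+\int_Zc_m(\N)\equiv db+\sum_{i=r}^m\kappa_{m-i}\dg{c_i(\rho)}_Z
\pmod2 .
\end{equation}
Finally, the lowest term of the Riemann--Roch formula for $q$ gives
\[
u:=\dg{\ch_r(\rho)}_Z=\dg{\ch_r(\rho')}_D .
\]

\begin{proof}[Proof of Theorem~\textup{\ref{thm:A}}]
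The examples are given in Subsection~\ref{ssec:sev}. For $m\le2$ there is
nothing else to prove, so let $m\ge3$.

We begin with part \eqref{A2}. By Kummer's theorem on binomial coefficients,
$v\bigl(\binom m{r-1}\bigr)\le\log_2m$. Lemma~\ref{lem:rr}\eqref{rr1} for $D$,
with $i=r-1$, then gives
\[
v(b)\ge\frac{r-1}2-\log_2m\ge\frac{m-2}4-\log_2m .
\]
By \eqref{eq:triple}, $3t$ is an integer combination of $b$ and of the numbers
$\dg{c_i(\rho)}_Z$ with $r\le i\le m$. By Lemma~\ref{lem:adams} these have
valuation at least $r-1-\alpha(i-1)\ge r-1-\log_2m$. So the same bound holds
for $v(t)$.

For part \eqref{A1}, suppose that $m\notin\{1,2,4,8\}$. We first show that $b$
is even. If $m$ is not a power of two, take $i=2^{v(m)}$ in \eqref{eq:star}.
Then $\binom mi$ is odd, while $i\le m/3<r$, so the left hand side is zero. If
$m=2^k$ with $k\ge4$, take $i=m=2r$. Then the left hand side is divisible by
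$2^{r-1-k}$, and $r-1-k\ge3$. In both cases $b$ is even.

It remains to see that $\int_Zc_m(\N)$ is even. We distinguish three cases.

\emph{The case $m=7$ or $m\ge9$.} Here $m<2^{r-1}$, so $\alpha(i-1)\le r-2$ for
$i\le m$. By Lemma~\ref{lem:adams} all the terms of the sum in \eqref{eq:par}
are even.

\emph{The case $m=3$ or $m=6$.} As $b$ is even, so are all the numbers
$\dg{c_i(\rho')}_D$, by \eqref{eq:star}. If $m=3$, then
$u=-\dg{c_2(\rho')}_D$. If $m=6$, Lemma~\ref{lem:rr}\eqref{rr2} for $D$ gives
\[
\dg{c_4(\rho')}_D=-6\dg{\ch_4(\rho')}_D\equiv9u\pmod 2 .
\]
So $u$ is even in both cases. By Lemma~\ref{lem:rr}\eqref{rr2} for $Z$, all the
terms of the sum in \eqref{eq:par} are even.

\emph{The case $m=5$.} Here $r=3$, and $c_1(\rho)$, $c_3(\rho)$, $c_5(\rho)$
are divisible by two. Hence $t\equiv\gamma\dg{c_4(\rho)}_Z$, and we may suppose
that $\gamma$ is odd. Then $d$ is even by \eqref{eq:wu1}. Modulo two, the
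series $c(\nu-\OO(1))$ is a power of $1+H$ whose exponent has the parity of
$\gamma-1$. So its coefficients in odd degrees are even. It follows that
$c_5(\N-\OO(1))=[c(\nu-\OO(1))\,c(\rho)]_5$ is divisible by two. By
\eqref{eq:double} the same is true of $j_*[Z]$, and therefore
$\int_Zc_5(\N)$ is even.
\end{proof}

\begin{rmk}
By taking general linear sections, Theorem~\ref{thm:A} applies to the degrees
of the double and triple loci of the general projection of any smooth variety
of codimension $m+1$ and dimension at least $2m$.
\end{rmk}

The same method gives some information in the exceptional dimensions.

\begin{prop}\label{prop:exc}
\begin{enumerate}
\item\label{exc8} If $m=8$ and $\gamma$ is odd, then $t$ is even.
\item\label{exc4} Let $m=4$ and let $\gamma$ be even. If $\I_T$ has pure
dimension one for a general line $T$, then $\int_{\I_T}\lambda$ is even.
\end{enumerate}
\end{prop}

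\begin{proof}
(1) Here $r=4$. By \eqref{eq:double} and the self-intersection formula,
\[
H\cdot j_*[Z]=c_9(\N)-Hc_8(\N-\OO(1))=c_9(\N-\OO(1)).
\]
By Lemma~\ref{lem:adams}, $c_i(\rho)$ is divisible by two for $i=1,3,5,7$, and
so is
\[
c_9(\rho)=8!\ch_9(\rho)-3!\,4!\ch_4(\rho)\ch_5(\rho).
\]
As in the case $m=5$ above, it follows that $c_9(\N-\OO(1))$ is divisible by
two. Hence $u=\int_X\ch_4(\rho)H^4\,j_*[Z]$ is even. By
Lemma~\ref{lem:rr}\eqref{rr2}, the numbers $\dg{c_i(\rho')}_D$ and
$\dg{c_i(\rho)}_Z$ are even for $i\ge1$. So $b$ is even by \eqref{eq:star} with
$i=8$, and $t$ is even by \eqref{eq:par}.

(2) We work modulo two on $X$ and write $c_i=c_i(\N)$. By \eqref{eq:wu1} $d$ is
even, so $c_1=c_5=0$. The coefficient of $h$ in
$c_4(\N-\OO(H-h))=\sum_{i\le4} c_i(h-H)^{4-i}$ is then $c_3$. Thus
\eqref{eq:double} and \eqref{eq:line} give
$\int_{\I_T}\lambda\equiv\dg{c_3c_4}$. We have $\Sq c_2=c_2+c_3+c_2^2$. Formula
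\eqref{eq:wu}, with $(z,i)$ equal to $(1,2)$, $(c_2,5)$ and $(c_2^2,3)$, gives
\[
\dg{c_2}\equiv10d,\qquad
\dg{c_3c_4}+\dg{c_2^2c_3}\equiv21\dg{c_2},\qquad
\dg{c_2^2c_3}\equiv84\dg{c_2^2}.
\]
Therefore $\dg{c_3c_4}\equiv0$.
\end{proof}

\section{First order congruences of $\p^{3m+1}$}\label{sec:5}

From now on $t=1$ and $m\ge3$. Sending a general point $p$ to its trisecant
line $L_p$ defines a rational map $\p^N\dashrightarrow\Gr(1,N)$. We write its
Pl\"ucker coordinates as forms without common factors. Let $\bb$ be the ideal
sheaf that they generate, let $\mu$ be the order of $\bb$ along $X$, and put
\[
\Omega:=\p^N\setminus(X\cup V(\bb)).
\]
The complement of $\Omega$ has codimension at least two. We do not assume that
$\I$ is irreducible or smooth. The first assertion below is the analogue of
the relation between multiplicity and degree in \cite{DP5}, and the last one
follows an argument of \cite{Pe}.

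\begin{lem}\label{lem:mu}
The Pl\"ucker forms have degree $3\mu$. Over each point of $\Omega$ the scheme
$\I$ has exactly one point. If $\mu=1$, then $X$ is the projection of a Severi
variety.
\end{lem}

\begin{proof}
Let $P$ be the universal line over a smooth dense open subset of the
congruence, whose lines meet $X$ in three reduced points. The birational map
$P\to\p^N$ lifts to the blow-up $Y$ of $\p^N$ along $X$. If $E$ is the
exceptional divisor, then $K_Y=-(3m+2)H+mE$ has degree $-2$ on the lines, as
$K_P$ has. So the ramification divisor of $P\to Y$ misses the general line $L$,
and $P\to Y$ is an open immersion near $L$. The map $Y\dashrightarrow\Gr(1,N)$
is then regular near $L$ and constant on $L$. If the forms have degree $k$,
this gives $(kH-\mu E)\cdot L=0$, that is, $k=3\mu$.

The map $\I\to\p^N$ is proper and dominant, hence surjective. Let
$(L,\xi,p)\in\I$ with $p\in\Omega$. On $L$ the Pl\"ucker forms vanish on the
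divisor $\mu(L\cap X)$, and they are not all zero. Hence $L\cap X=\xi$ and the
forms are proportional on $L$. So $L_x=L_p$ for general $x\in L$, which gives
$L=L_p$.

The directions of the lines $L_p$ define a section of $\Tt_{\p^N}(3\mu-2)$. If
$\mu=1$, the Euler sequence shows that the Pl\"ucker forms are
$x_iQ_j-x_jQ_i$ for some quadrics $Q_i$. They vanish on $X$, so
$Q_i=\ell x_i$ on $X$ for some $\ell\in H^0(\OO_X(1))$. No quadric contains
$X$, because its trisecants fill up the space. If $\ell$ were a linear form, we
would get $Q_i=\ell x_i$ identically, and all the Pl\"ucker forms would be
zero. So $x_0,\dots,x_N,\ell$ embed $X$ in $\p^{N+1}$ as a Severi variety.
\end{proof}

We now control $V(\bb)$ outside $X$. Let $\A$ be the smooth variety of all the
triples $(L,\xi,p)$ with $p\in L\setminus X$ and $\xi\subset L\setminus\{p\}$
of length three, and let $\pi:\Xi\to\A$ be the universal subscheme. The part
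$\I^\circ$ of $\I$ over $\p^N\setminus X$ is locally defined in $\A$ by
$3(m+1)$ equations. Their differential is a map $\Tt_\A\to\pi_*\N$ on
$\I^\circ$. Its restriction
\[
\delta:\Tt_{\A/\p^N}\longrightarrow\pi_*\N
\]
is a map between bundles of rank $3m+3$. Where it is invertible,
$\I^\circ\to\p^N$ is \'etale.

The bundle $\Tt_{\A/\p^N}$ is an extension of $U:=\Hom(\OO(-\lambda),V/S)$ by
$\pi_*\OO_\Xi(3\lambda-3h)$, and $\pi_*\OO_\Xi$ has a filtration with quotients
$\OO$, $\OO(h-\lambda)$, $\OO(2h-2\lambda)$. Put
$\Theta:=\pi_*\N-\Tt_{\A/\p^N}$. Since $\det\N=\OO(\gamma\lambda)$ on $\Xi$,
\begin{align*}
c_1(\Theta)&=\bigl(3\gamma\lambda+3(m+1)(h-\lambda)\bigr)-6(\lambda-h)
-\bigl((3m+1)\lambda+h\bigr)\\
&=(3m+8)h-s\lambda,\qquad\text{where } s:=6m+10-3\gamma .
\end{align*}

By a \emph{model} we mean a smooth variety $W$ with a proper birational
morphism onto an open subset of $\p^N\setminus X$, such that $\bb\OO_W$ is
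invertible. A model maps to the variety of pairs $(p,L)$ with $p\notin X$.
Since $\I^\circ$ is finite over this variety and $W$ is normal, $W$ maps to
$\I^\circ$. On $W$ we consider the torsion sheaves
\[
\K:=\coker\delta,\qquad\Cc:=\coker(\Tt_W\to\Tt_{\p^N}).
\]
The length of $\Cc$ along a prime divisor $E\subset W$ is the discrepancy
$a(E)$ of $E$ over $\p^N$.

\begin{lem}\label{lem:half}
\begin{enumerate}
\item On every model there is a subsheaf $\K_1\subset\K$ with surjections
$\Cc\to\K_1$ and $\Cc(h-\lambda)\to\K/\K_1$.
\item The map $\I\to\p^N$ is an isomorphism over $\Omega$. There $\delta$ is
invertible and $\lambda=(3\mu-1)h$. Moreover
\begin{equation}\label{eq:s}
s(3\mu-1)=3m+8 .
\end{equation}
\item For every prime divisor $E$ of a model,
\begin{equation}\label{eq:half}
\ord_E(\det\delta)=s\ord_E(\bb)\le2a(E).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
(1) Work locally, in affine coordinates for which $p$ is at infinity. The line
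is $\tau\mapsto(\tau,u_0+\tau u_1)$, the scheme $\xi$ is given by a monic cubic
$f(\tau)$, and $X$ is given near $\xi$ by a vector $F$ of $m+1$ equations. Then
$\I^\circ$ is defined by $F(\tau,u_0+\tau u_1)\equiv0\pmod f$. The differential
is
\[
(\dot u_0,\dot u_1,\dot f)\longmapsto
\partial F\cdot(\dot u_0+\tau\dot u_1)-(F/f)\dot f\pmod f ,
\]
where $\partial F$ is the Jacobian matrix in the last $N-1$ coordinates. The
variations $\dot u_0$ are those of $U$.

Let $M$ be the quotient of $\pi_*\N$ by the $\pi_*\OO_\Xi$-submodule generated
by $F/f$, and let $\bar U$ be the image of $U$ in $M$. Then $\K=M/\bar U$. The
derivative of $F$ along the line is a multiple of $F/f$ modulo $f$. Since $X$
is smooth, it follows that $\bar U$ generates $M$ over $\pi_*\OO_\Xi$, that is,
\[
M=\bar U+\tau\bar U+\tau^2\bar U .
\]
Put $\K_1=(\bar U+\tau\bar U)/\bar U$. This is a quotient of the bundle
$\Hom(\OO(-h),V/S)$ of the variations $\dot u_1$, hence of $\Tt_{\p^N}$. As $W$
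maps to $\I^\circ$, the differential vanishes on $\Tt_W$. So $\K_1$ is a
quotient of $\Cc$. The class of $\tau$ generates the piece $\OO(h-\lambda)$ of
$\pi_*\OO_\Xi$, and multiplication by it gives a surjection
$\K_1(h-\lambda)\to\K/\K_1$.

(2) On the model $\Omega$ we have $\Cc=0$, hence $\K=0$. Thus $\I$ is \'etale
over $\Omega$, and bijective by Lemma~\ref{lem:mu}. The Pl\"ucker class is
$h+\lambda=3\mu h$. Since $\Pic\Omega=\Z h$ and $c_1(\Theta)=0$ on $\Omega$, we
get \eqref{eq:s}.

(3) We may compute on a model $W$ which is proper over $\p^N\setminus X$. If
$\bb\OO_W=\OO(-B)$, then $\lambda=(3\mu-1)h-B$, and so $c_1(\Theta)=sB$. The
divisors $\operatorname{div}(\det\delta)$ and $sB$ are exceptional and linearly
equivalent, hence equal. The inequality follows from (1), because
$\ord_E(\det\delta)$ is the length of $\K$ along $E$.
\end{proof}

\begin{lem}\label{lem:83}
The case $m=8$, $\mu=3$ does not occur.
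\end{lem}

\begin{proof}
Here $s=4$ and $r=4$. By Lemmas~\ref{lem:split} and \ref{lem:adams}, for
$i\le3$ we have $\ch_i(\N)=p_iH^i/i!$ with $p_i=\sum n_aa^i\in\Z$. Put
$G(x)=\sum_{i\le3}p_ix^i/i!$. On any smooth projective variety mapping to
$\I^\circ$, Riemann--Roch for the local complete intersection morphism $\pi$
\cite[\S18.3]{Fu} gives, in degrees at most three,
\begin{equation}\label{eq:chT}
\ch\Theta=\bigl(G(\lambda)-e^{3\lambda-3h}\bigr)
\bigl(1+e^{h-\lambda}+e^{2h-2\lambda}\bigr)
-\bigl(26e^\lambda-e^{\lambda-h}-1\bigr).
\end{equation}
On a linear space contained in $\Omega$ we have $\Theta=0$ and $\lambda=8h$, so
\begin{equation}\label{eq:G}
\begin{split}
G(8h)&=e^{21h}+\frac{26e^{15h}-e^{14h}-e^{7h}}{1+e^{7h}+e^{-7h}}\\
&=9+144h+2048\,\frac{h^2}2+25428\,\frac{h^3}6
\end{split}
\end{equation}
in degrees at most three. Since $8^3$ does not divide $25428$, there is no
$\p^3$ in $\Omega$. As $X$ has codimension nine, $V(\bb)$ has an irreducible
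component $\Gamma\not\subset X$ of codimension two or three.

The blow-up of a component of codimension two would give a divisor with
$a(E)=1$ and $\ord_E(\bb)\ge1$, against \eqref{eq:half}. So $\Gamma$ has
codimension three, and a general plane lies in $\Omega$. By \eqref{eq:G},
\[
p_1=18,\qquad p_2=32 .
\]

Let $\mathfrak m$ be the maximal ideal at the generic point of $\Gamma$.
Suppose that $\bb\subset(x)+\mathfrak m^2$ for some regular system of
parameters $x,y,z$. Then the blow-up with weights $(2,1,1)$ gives a divisor
with $a(E)=3$ and $\ord_E(\bb)\ge2$, again against \eqref{eq:half}. Hence $\bb$
contains two elements with independent linear parts. So, near a general point
of $\Gamma$,
\[
\bb=(x,y,z^k),\qquad k\ge1,
\]
where $x,y,z$ generate the ideal of $\Gamma$.

We obtain a model $W$ over a neighbourhood of this point by blowing up $k$
times the reduced base locus, which at each step is a copy of $\Gamma$. The
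exceptional divisors $E_1,\dots,E_k$ have $a(E_i)=2i$ and $\ord_{E_i}(\bb)=i$.
Thus equality holds in \eqref{eq:half} for every prime divisor of $W$, and the
two surjections of Lemma~\ref{lem:half} are isomorphisms in codimension one.
The sheaf $\Cc$ has projective dimension one, so it has no associated points of
higher codimension. The two surjections are therefore isomorphisms, and in the
Grothendieck group of $W$
\begin{equation}\label{eq:KT}
\Theta=\K=(\Tt_{\p^N}-\Tt_W)\cdot(\OO+\OO(h-\lambda)).
\end{equation}

We restrict to a fibre $\Pi\cong\p^2$ of $E_k\to\Gamma$. On $\Pi$ we have
$h=0$, and $\lambda=-\sum_i iE_i$ is the class of a line. Moreover
$\Tt_W|_\Pi=\Tt_\Pi+\OO(-\lambda)+(N-3)\OO$. So \eqref{eq:KT} gives
\[
\ch\Theta=(4-3e^\lambda-e^{-\lambda})(1+e^{-\lambda})=-4\lambda-2\lambda^2,
\]
while \eqref{eq:chT} gives
\[
\ch\Theta=\bigl(8+15\lambda+\tfrac{23}2\lambda^2\bigr)
\bigl(3-3\lambda+\tfrac52\lambda^2\bigr)-(25e^\lambda-1)=-4\lambda-3\lambda^2 .
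\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:B}}]
By Theorem~\ref{thm:A}, $m=4$ or $m=8$. Since $\mu\ge1$ and $s=6m+10-3\gamma$,
equation \eqref{eq:s} leaves the following possibilities:
\[
\begin{array}{c|ccc|ccc}
m&4&4&4&8&8&8\\ \hline
\mu&1&2&7&1&3&11\\
s&10&4&1&16&4&1\\
\gamma&8&10&11&14&18&19
\end{array}
\]
If $\mu=1$, then by Lemma~\ref{lem:mu} and Zak's classification $X$ is the
projection of $\Gr(1,5)$ or of the variety of type $E_6$.

For $m=8$, the value $\mu=3$ is excluded by Lemma~\ref{lem:83}, and $\mu=11$ by
Proposition~\ref{prop:exc}\eqref{exc8}.

Let $m=4$ and $\mu=2$. A general line $T$ lies in $\Omega$, so $\I_T\cong T$
and $\int_{\I_T}\lambda=5$ by Lemma~\ref{lem:half}. Since $\gamma=10$, this
contradicts Proposition~\ref{prop:exc}\eqref{exc4}.

There remains $m=4$, $\mu=7$. Then $\Pic X=\Z H$ and $K_X=(\gamma-14)H=-3H$. If
$X$ were not linearly normal, it would be the projection of a Severi variety,
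hence of $\Gr(1,5)$, which has index six. So we are in case \eqref{open}.
\end{proof}

\end{document}
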